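\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[OT2,T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\Sel}{\mathrm{Sel}}
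\newcommand{\rk}{\mathrm{rk}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Quadratic twists of elliptic curves and Selmer rank two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\Q$ be any elliptic curve with no rational point of order $2$. We prove that infinitely many quadratic twists of $E$ have $2^\infty$-Selmer rank exactly $2$ and a rational point of infinite order. There are at least $D^{1/2-\varepsilon}$ such twists up to $D$, and they occur with every local behaviour that parity allows. Given the finiteness of the Shafarevich--Tate group, they have Mordell--Weil rank exactly $2$. The proof plays the average size of $2$-Selmer groups against an upper bound sieve for the prime values of a binary cubic form.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

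\section{Introduction}

This paper concerns quadratic twists whose rank is larger than parity requires.

Our main result produces twists of rank exactly two. For an elliptic curve $E/\Q$ and a non-zero integer $d$, let $E^d$ be the quadratic twist of $E$ by $\Q(\sqrt d)$. Write $\rk_2(E^d)$ for the $2^\infty$-Selmer rank, that is, the corank of $\Sel^{2^\infty}(E^d/\Q)$.

\begin{theorem}\label{main}
Let $E/\Q$ be an elliptic curve with $E(\Q)[2]=0$ and let $\varepsilon>0$. For all sufficiently large $D$ there are at least $D^{1/2-\varepsilon}$ squarefree integers $d$ with $|d|\le D$ such that
\begin{equation}\label{goal}
E^d(\Q)\textup{ is infinite}\qquad\textup{and}\qquad \Sel^{2^\infty}(E^d/\Q)\cong(\Q_2/\Z_2)^2 .
\end{equation}
\end{theorem}

The hypothesis holds for $100\%$ of elliptic curves ordered by height. The following is an immediate consequence.

\begin{cor}\label{MW}
Let $E$ be as in Theorem \ref{main}, and suppose that $\Sha(E^d/\Q)[2^\infty]$ is finite for all $d$. Then infinitely many quadratic twists of $E$ have Mordell--Weil rank exactly $2$ and no $2$-torsion in their Shafarevich--Tate group.
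\end{cor}

The finiteness of Shafarevich--Tate groups has recently been announced by OpenAI; see \cite[\S1]{Geh}, where it is quoted and applied. With that theorem Corollary \ref{MW} is unconditional. Nothing else in this paper depends on it.

The parity of $\rk_2(E^d)$ is governed by local data. This goes back to Kramer, and the resulting statistics were found by Klagsbrun--Mazur--Rubin \cite{KMR13} and, for principally polarised abelian varieties, by Morgan \cite{Mor}. Smith \cite{Smi22,Smi25} has shown that $\rk_2(E^d)\le1$ for $100\%$ of $d$. Thus the twists in Theorem \ref{main} have density zero, and twists of $2$-Selmer rank $2$, which are plentiful, almost always have $\rk_2=0$.

Twists of rank \emph{at least} $2$ have long been known. Mestre \cite{Mes} constructed infinitely many when $j(E)\neq0,1728$, and Gouv\^ea--Mazur \cite{GM} obtained $D^{1/2-\varepsilon}$ of them from the parity conjecture. The difficulty is to bound the rank from above in such thin families. Byeon--Jeong \cite{BJ} found infinitely many curves of rank exactly $2$ assuming the parity conjecture, and Zywina \cite{Zyw} did so unconditionally in a non-isotrivial family. Achenjang--Woo \cite[Theorem 10.1]{AW} have since obtained infinitely many quadratic twists of rank exactly $2$ for the curves in an explicit family. Like the rank one theorem of Koymans--Pagano \cite{KP}, these results rest on making several polynomials prime at once. For a curve without rational $2$-torsion that approach calls for a linear form and a binary cubic form to be prime simultaneously, and our method avoids this. As far as we know, no such curve was previously known to have infinitely many quadratic twists with $\rk_2=2$. We do not treat curves with a rational point of order $2$.

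Theorem \ref{main} comes from the following more precise statement. Applied to the twists of $E$, it shows that parity is the only local obstruction to rank two.

\begin{theorem}\label{local}
Let $E/\Q$ be an elliptic curve with $E(\Q)[2]=0$ and $\rk_2(E)$ even. Let $\Sigma$ be a finite set of places of $\Q$ and let $\varepsilon>0$. For all sufficiently large $D$ there are at least $D^{1/2-\varepsilon}$ squarefree integers $0<d\le D$ which satisfy \eqref{goal} and are squares in $\Q_v$ for all $v\in\Sigma$.
\end{theorem}

\begin{example}
The curve $X_0(11)$ has no rational $2$-torsion and has $\rk_2=0$. So it has $2^\infty$-Selmer rank exactly $2$ over infinitely many real quadratic fields in which any given finite set of primes splits.
\end{example}

We now outline the proof of Theorem \ref{local}. Write $E$ as $\mathsf y^2=f(\mathsf x)$ and let $F(x,z)=z^3f(x/z)$. As in \cite{GM} we twist by $d=zF(x,z)$, so that $E^d$ has an evident point. By a theorem of Heath-Brown--Moroz \cite{HBM} we can take $F(x,z)$ to be prime. For suitable $x$ and $z$ we then bound the $2$-Selmer group of $E^d$ by a group $\cS(z,x)$ of odd dimension, whose definition does not involve the prime $F(x,z)$. If this dimension is $1$ then \eqref{goal} holds.

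The theorem of Heath-Brown--Moroz gives no control over the large prime factors of $z$, so we cannot choose $\cS(z,x)$. Instead we count the failures. We show that $\cS(z,x)$ has average size at most $3$, away from a negligible set of $z$. Its size is $2$ or at least $8$, so at most $1/6$ of all pairs $(x,z)$ fail. We then apply an upper bound sieve to the failing pairs. This overestimates the number of prime values by a factor which on average is $\frac92\cdot2^\rho$, where $\rho=1/[\Q(E[2]):\Q]\le1/3$. Since
\[\tfrac16\cdot\tfrac92\cdot2^{1/3}<\tfrac{19}{20},\]
some prime values are left over.

Several ingredients are adapted from elsewhere. The idea of following a Selmer group as ramified primes are added one at a time is due to Swinnerton-Dyer \cite{SD} and Klagsbrun--Mazur--Rubin \cite{KMR14}. The value $3$ is the familiar first moment of \cite{PR,Smi22}; we give a direct proof because we need the bound with the large primes of $z$ held fixed. Using the large sieve at the roots of a congruence to allow arbitrary weights on one variable is an idea of Fouvry--Iwaniec \cite{FoI}; see \cite{Wel} for related large sieve inequalities in the cubic case.

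\subsection*{Layout of the paper}
In \S2 we recall the local conditions for quadratic twists and compute the mean effect of one ramified prime. In \S3 we define the groups $\cS(z,x)$ and prove the criterion for \eqref{goal}. Section 4 contains a character sum estimate, which is used in \S5 to bound the proportion of failing pairs. The sieve is carried out in \S6. Theorems \ref{main} and \ref{local} are deduced in \S7.

\subsection*{Notation}
Dimensions are over $\mathbb F_2$. Cohomology classes are denoted $\fa,\fb,\fc$ and written additively, and $\fa_v$ is the restriction of $\fa$ to $\Q_v$. The letter $p$ denotes a prime, $\varphi$ is Euler's function, $\omega(n)$ is the number of primes dividing $n$, and $e(u)=e^{2\pi iu}$. Implied constants may depend on the model of $E$, on $\Sigma$, and on small parameters $\varepsilon$ and $\delta$.

\section{Selmer structures on $E[2]$}

Let $E:\mathsf y^2=f(\mathsf x)$, where $f\in\Z[\mathsf x]$ is a monic irreducible cubic of discriminant $\Delta$. Let $\theta$ be a root of $f$ and put $L=\Q(\theta)$. Let $\Sigma$ be a finite set of places containing $\infty$, $2$, $3$ and the primes dividing $\Delta$. We write $E^d$ as $d\mathsf y^2=f(\mathsf x)$ and identify $E^d[2]$ with $V=E[2]$.

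\subsection{Local conditions}
For a field $k\supseteq\Q$ we have
\[H^1(k,V)=\ker\left(\Nm:(L\otimes k)^\times/(L\otimes k)^{\times2}\to k^\times/k^{\times2}\right),\]
and the Kummer map of $E^d$ sends a point $(\mathsf x,\mathsf y)$ with $\mathsf y\ne0$ to $d(\mathsf x-\theta)$. For $d\in\Q_v^\times$ let $\cL_v(d)\subseteq H^1(\Q_v,V)$ be the image of $E^d(\Q_v)$.

For $p\notin\Sigma$ put $w_p=\dim E(\Q_p)[2]$. Then $(-1)^{w_p}=(\frac\Delta p)$, the group $H^1_\ur(\Q_p,V)$ has dimension $w_p$, and $f$ has $\nu(p)=2^{w_p}-1$ roots modulo $p$.

A subspace of a quadratic space is \emph{Lagrangian} if it is its own orthogonal complement and the form vanishes on it. The next result is contained in \cite[\S4]{PR} and \cite[\S5]{KMR13}; see also \cite[\S10]{Mor}.

\begin{proposition}\label{forms}
There are quadratic forms $q_v:H^1(\Q_v,V)\to\mathbb F_2$, whose bilinear forms are the local Tate pairings, such that:
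\begin{itemize}
\item[(i)] $\sum_vq_v(\fa_v)=0$ for all $\fa\in H^1(\Q,V)$;
\item[(ii)] every $\cL_v(d)$ is Lagrangian;
\item[(iii)] for $p\notin\Sigma$, the space $\cL_p(d)$ equals $H^1_\ur(\Q_p,V)$ if $d$ has even valuation, and meets it trivially if $d$ has odd valuation.
\end{itemize}
\end{proposition}

Lagrangians meeting $H^1_\ur(\Q_p,V)$ trivially are parametrised by alternating forms in $w_p$ variables. So there is one if $w_p\le1$ and there are two if $w_p=2$. In the latter case both have the form $\cL_p(d)$, one for each square class $d$ of odd valuation. Indeed, let $e_1,e_2,e_3\in\Z_p$ be the roots of $f$. The only element of $\cL_p(d)$ with valuations $(0,1,1)$ modulo $2$ is the image $(*,d(e_1-e_2),d(e_1-e_3))$ of $(e_1,0)$, and this determines the class of $d$.

\subsection{Changing one local condition}
By a \emph{Selmer group} we mean the subgroup of $H^1(\Q,V)$ cut out by a Lagrangian at each place, equal to $H^1_\ur$ at almost all places.

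\begin{lemma}\label{change}
Let $\cS$ and $\cS'$ be Selmer groups whose conditions agree away from $v$ and are $W$ and $W'$ at $v$. There is a Lagrangian $Z\subseteq H^1(\Q_v,V)$ such that $\cS$ and $\cS'$ have images $Z\cap W$ and $Z\cap W'$. Moreover
\[\dim\cS-\dim\cS'=\dim(Z\cap W)-\dim(Z\cap W')\equiv\dim W/(W\cap W')\pmod2.\]
\end{lemma}

\begin{proof}
Let $Z$ be the image of the group obtained by dropping the condition at $v$. It is Lagrangian by Poitou--Tate duality and Proposition \ref{forms}(i). This gives everything but the congruence, which is \cite[Theorem 3.9]{KMR13}.
\end{proof}

For $\fa\in H^1(\Q,V)$ let $\chi_\fa$ be the Hecke character of $L(\sqrt\fa)/L$, and put
\[t_\fa(p)=\sum_{\Nm\,\fp=p}\chi_\fa(\fp),\]
the sum being over primes of $L$. Thus $t_0(p)=2^{w_p}-1$ for $p\notin\Sigma$.

\begin{lemma}\label{step}
Let $p\notin\Sigma$ and let $\cS$ be a Selmer group with the unramified condition at $p$. Let $\cS_1$ and $\cS_2$ be obtained by replacing this condition by $\cL_p(d)$, for the two square classes $d$ of odd valuation. Then
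\[\frac{|\cS_1|+|\cS_2|}2=2^{-w_p}\Big(|\cS|+3\sum_{\fa\in\cS}t_\fa(p)\Big).\]
\end{lemma}

\begin{proof}
Write $w=w_p$, take $Z$ as in Lemma \ref{change}, and let $j=\dim(Z\cap H^1_\ur)$. The maps $\fa\mapsto\chi_\fa(\fp)$ with $\Nm\,\fp=p$ are given by the $2^w-1$ non-trivial characters of $H^1_\ur(\Q_p,V)$. Exactly $2^{w-j}-1$ of them are trivial on $\cS$. So the right hand side is $|\cS|\,(3\cdot2^{-j}-2^{1-w})$.

We compute the left hand side in each case. If $j=w$ then $Z=H^1_\ur$, and it is $2^{-w}|\cS|$. If $(w,j)=(1,0)$ then $Z=\cL_p(d)$, and it is $2|\cS|$. If $(w,j)=(2,1)$ then each $Z\cap\cL_p(d)$ has odd dimension, and it is $|\cS|$. Finally, if $(w,j)=(2,0)$ then $Z$ is one of the two spaces $\cL_p(d)$ and, by parity, meets the other trivially. The left hand side is then $\frac52|\cS|$. The two sides agree in every case.
\end{proof}

\section{Quadratic twists with a rational point}

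From now on we assume that $\rk_2(E)$ is even. Since the Cassels--Tate pairing is alternating and $E(\Q)[2]=0$, we have
\begin{equation}\label{cassels}
\dim\Sel^2(E^d/\Q)\equiv\rk_2(E^d)\pmod 2
\end{equation}
for every $d$. In particular $\dim\Sel^2(E/\Q)$ is even.

\subsection{The choice of model}\label{model}
Put $N=4\prod_{p\in\Sigma}p$. Replacing $\theta$ by $N^{2i}\theta+Nj$, with $i\ge1$ and $j\in\Z$, changes neither $E$ nor the condition on $\Sigma$. We make such a replacement. Then $\theta/N$ is an algebraic integer, whose minimal polynomial we call $g$, and
\begin{equation}\label{F}
F(x,z):=z^3f(x/z)=(Nz)^3g\big(x/(Nz)\big)\equiv x^3\pmod{Nz}.
\end{equation}
Let $\chi_\Delta$ be the Dirichlet character modulo $N$ attached to $\Q(\sqrt\Delta)$. We choose $i$ and $j$, an integer $0<x_0<N$, and a Lagrangian $W_\infty\subseteq H^1(\mathbb R,V)$, as follows.
\begin{itemize}
\item[(A)] Suppose $\Delta$ is not a square. We arrange that $f(1)>0$, choose $x_0$ with $\chi_\Delta(x_0)=-1$, and put $W_\infty=\cL_\infty(1)$.
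\item[(B)] Suppose $\Delta$ is a square. Then $f$ has three real roots. Taking $i$ large, we arrange that $1$ lies between the smallest two, so again $f(1)>0$. We put $x_0=1$. The space $H^1(\mathbb R,V)$ is a hyperbolic plane, and we let $W_\infty$ be its Lagrangian different from $\cL_\infty(1)$.
\end{itemize}

\subsection{The groups $\cS(z,x)$}

\begin{defi}
Let $z\ge1$ be coprime to $N$ and let $x$ be coprime to $z$. Define $\cS(z,x)$ to be the Selmer group with the conditions $W_\infty$ at $\infty$, $\cL_p(1)$ at $p\mid N$, $\cL_p(xz)$ at $p\mid z$, and $H^1_\ur$ elsewhere. As $x$ ranges over $(\Z/z\Z)^\times$, let $M(z)$ be the average of $|\cS(z,x)|$ and let $\beta(z)$ be the proportion of $x$ with $\dim\cS(z,x)\ge3$.
\end{defi}

Let $z^\flat$ be the largest divisor of $z$ composed of primes with $w_p=2$. By \S2.1, the group $\cS(z,x)$ depends on $x$ only through the symbols $(\frac xp)$ with $p\mid z^\flat$. Lemma \ref{change} gives $M(z)\ll4^{\omega(z)}$.

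For $p\nmid Nz$, the group $\cS(zp,x)$ is obtained from $\cS(z,xp)$ by imposing $\cL_p(xzp)$ at $p$. Lemma \ref{step} and the Chinese remainder theorem therefore give
\begin{equation}\label{recursion}
M(zp)=2^{-w_p}M(z)+3(1-2^{-w_p})+\frac{3\cdot2^{-w_p}}{\varphi(z)}\sum_{x\in(\Z/z\Z)^\times}\ \sum_{0\ne\fa\in\cS(z,x)}t_\fa(p).
\end{equation}

\begin{lemma}\label{odd}
If $z\equiv x_0\pmod N$ then $\dim\cS(z,x)$ is odd. Consequently $6\beta(z)\le M(z)-2$.
\end{lemma}

\begin{proof}
We pass from $\Sel^2(E/\Q)$ to $\cS(z,x)$ one place at a time, using Lemma \ref{change}. The primes dividing $z$ multiply $(-1)^{\dim}$ by $\chi_\Delta(z)$, which is $-1$ in case (A) and $1$ in case (B). The infinite place contributes $1$ in case (A) and $-1$ in case (B). So the dimension is odd, and $|\cS(z,x)|$ is $2$ or at least $8$.
\end{proof}

\subsection{A criterion for Selmer rank two}

\begin{proposition}\label{criterion}
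Let $x$ and $z$ be positive integers congruent to $x_0$ modulo $N$, such that $f$ has no root between $1$ and $x/z$. Suppose that $\ell=F(x,z)$ is prime and put $d=z\ell$. Then $d$ is a square in $\Q_v$ for all $v\in\Sigma$. If $\dim\cS(z,x)=1$ then \eqref{goal} holds.
\end{proposition}

\begin{proof}
As $\ell$ is prime, $x$ and $z$ are coprime, and $\ell\nmid Nz$ by \eqref{F}. We have $d>0$ and $d\equiv x_0^4\pmod N$, which gives the first claim. At $p\mid z$ the square class of $d$ is that of $xz$. So the conditions defining $\Sel^2(E^d/\Q)$ and $\cS(z,x)$ agree except at $\ell$ and, in case (B), at $\infty$. Since $\chi_\Delta(d)=1$, Lemma \ref{change} also shows that $\dim\Sel^2(E^d/\Q)$ is even.

The point $P=(x/z,1/z^2)\in E^d(\Q)$ has Kummer class $\fc=\ell(x-\theta z)$. This element is congruent to $x^4$ modulo $Nz$, so $\fc_p=0$ for all $p\mid Nz$. The element $x-\theta z$ generates a prime of norm $\ell$. Hence $\fc$ has odd valuation precisely at the other primes above $\ell$. In particular $\fc\ne0$. The torsion in $E^d(\Q)$ has odd order, so $P$ has infinite order.

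We claim that
\begin{equation}\label{bound}
\dim\Sel^2(E^d/\Q)\le1+\dim\cS(z,x).
\end{equation}
In case (A) we have $\chi_\Delta(\ell)=-1$, so $\cL_\ell(d)$ is one-dimensional. The classes vanishing at $\ell$ form a subgroup of index at most $2$ in $\Sel^2(E^d/\Q)$, and this subgroup lies in $\cS(z,x)$.

In case (B) the field $L$ is cyclic. Let $\fc'$ be the image of $\fc$ under a generator of $\mathrm{Gal}(L/\Q)$. It too is trivial at all $p\mid Nz$ and unramified at all primes other than $\ell$. Modulo $2$, the valuations of $\fc$ and $\fc'$ above $\ell$ are two different permutations of $(0,1,1)$. So these classes form a basis of $H^1(\Q_\ell,V)/H^1_\ur$. Their signs are two different permutations of $(+,-,-)$. So $\fc_\infty$ and $\fc'_\infty$ form a basis of $H^1(\mathbb R,V)$ and pair non-trivially, and $\fc_\infty$ spans $\cL_\infty(1)$.

Let $\mathcal T$ consist of those $\fa\in\Sel^2(E^d/\Q)$ for which $\fb=\fa+j\fc'$ is unramified at $\ell$ for some $j\in\mathbb F_2$. This is a subgroup of index $2$. The linear map $\fa\mapsto\fb$ is injective on $\mathcal T$, because $\fc'_\infty\notin\cL_\infty(1)$. The class $\fb$ satisfies the conditions for $\cS(z,x)$ at every finite place, so $q_\infty(\fb_\infty)=0$ by Proposition \ref{forms}(i). Thus either $\fb_\infty\in W_\infty$ or $\fb_\infty=\fc_\infty$.

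Suppose the latter. As $\fa_\infty\in\cL_\infty(1)$ we must have $j=0$, and then $\fa_\ell\in\cL_\ell(d)\cap H^1_\ur=0$. Now $\fa$ pairs trivially with $\fc'$ at every finite place and non-trivially at $\infty$, contradicting reciprocity. So $\mathcal T$ embeds in $\cS(z,x)$, which proves \eqref{bound}.

If $\dim\cS(z,x)=1$, it follows that $\Sel^2(E^d/\Q)$ has dimension $2$. This group is the $2$-torsion of $\Sel^{2^\infty}(E^d/\Q)$. The corank of the latter is positive, and is even by \eqref{cassels}. This gives \eqref{goal}.
\end{proof}

\section{Character sums attached to cohomology classes}

Here we obtain the cancellation needed in the last term of \eqref{recursion}. For $\fa\in H^1(\Q,V)$ let $n(\fa)$ be the product of the primes outside $\Sigma$ at which $\fa$ is ramified.

We use the following consequence of the zero density theorem for Hecke $L$-functions (\cite{Hux}; see also \cite[Theorem 1.1]{HT}). There is a constant $C=C(L)$ such that, for $0<\kappa<1/2$, at most $O(R^{C\kappa+\varepsilon})$ primitive finite order Hecke characters of $L$ with conductor of norm at most $R$ have a zero of their $L$-function in the region $\mathrm{Re}(s)\ge1-\kappa$, $|\mathrm{Im}(s)|\le2$.

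\begin{lemma}\label{characters}
For $0\neq\fa\in H^1(\Q,V)$ the quantity
\[B(\fa)=\max_{c\in(\Z/N\Z)^\times}\ \sup_{y\geq3}\ \Big|\sum_{p\le y,\ p\equiv c\ (N)}\frac{t_\fa(p)}p\Big|\]
is finite. There is a set $\mathcal E$ of non-zero classes with $\sum_{\fa\in\mathcal E}n(\fa)^{-2/3}<\infty$ such that $B(\fa)\ll\log\log\log(100\,n(\fa))$ for all non-zero $\fa\notin\mathcal E$.
\end{lemma}

\begin{proof}
For a Dirichlet character $\psi$ modulo $N$, let $\chi$ be the primitive character inducing $\chi_\fa\cdot(\psi\circ\Nm)$. It is non-trivial. Otherwise $\psi^2$ would be trivial on the absolute Galois group of $L$, so that $\psi^6=1$ and $\chi_\fa=\psi^3\circ\Nm$. Then $\fa$ would be represented by a rational number $r$ whose norm $r^3$ is a square, giving $\fa=0$.

By Mertens' estimates we have, uniformly in $\chi$,
\[\sum_{\Nm\,\fp\le y}\frac{\chi(\fp)}{\Nm\,\fp}=\log L\Big(1+\frac1{\log y},\chi\Big)+O(1).\]
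By orthogonality of the characters $\psi$ it is therefore enough to bound $\log L(s,\chi)$ for $1<s\le2$. Since $L(1,\chi)\ne0$, this shows that $B(\fa)$ is finite.

Let $\mathcal E$ be the set of non-zero $\fa$ for which one of these functions $L(s,\chi)$ vanishes in the disc $|s-2|\le1+\kappa$. The conductor of $\chi$ has norm $O(n(\fa)^3)$, and the pair $(\chi,\psi)$ determines $\fa$. So if we fix $\kappa$ small enough, $\mathcal E$ has $O(R^{1/2})$ elements with $n(\fa)\le R$. The series in the statement then converges.

Now let $\fa\notin\mathcal E$, and put $n=100\,n(\fa)$ and $u=1/\log\log n$. The convexity bound and the Borel--Carath\'eodory theorem give $\log L(s,\chi)\ll\log n$ for $|s-2|\le1+\kappa/2$. The Euler product gives $|\log L(s,\chi)|\le3\log\zeta(1+u)$ for $|s-2|\le1-u$. By Hadamard's three circles theorem,
\[\log L(s,\chi)\ll(\log n)^{O(u)}\log\zeta(1+u)\ll\log\log\log n\qquad\text{for }|s-2|\le1.\qedhere\]
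\end{proof}

\section{The average size of the groups $\cS(z,x)$}

In this section we bound the average of $\beta(z)$ against the weights which will come from the sieve.

\subsection{Statement of the result}
For $z$ coprime to $N$ put $\lambda(z)=\log z^\flat/\log z\in[0,1]$, with $\lambda(1)=0$, and
\[\fS(z)=\frac N{\varphi(N)}\prod_{p\nmid Nz}\frac{p-\nu(p)}{p-1},\qquad\sigma=\frac N{\varphi(N)}\prod_{p\nmid N}\frac{p+1-\nu(p)}p .\]
Taken in increasing order of $p$, these products converge to positive limits by the prime ideal theorem. Let $\rho$ be the density of the primes with $w_p=2$. It is $1/6$ in case (A) and $1/3$ in case (B).

\begin{proposition}\label{average}
For $0<a<b$ we have
\[\limsup_{Y\to\infty}\frac1{\log Y}\sum_{\substack{Y^a\le z\le Y^b\\ z\equiv x_0\ (N)}}\frac{\fS(z)\beta(z)}{z\,(1-\lambda(z)/2)}\le\frac{2^\rho}6\cdot\frac{\sigma(b-a)}N .\]
\end{proposition}

The proof takes up the rest of the section. All limits are as $Y\to\infty$.

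\subsection{A random integer}
Put $s=1+1/\log Y$ and $h(p)=(p-1)/(p-\nu(p))$, so that $\fS(z)=\fS(1)\prod_{p\mid z}h(p)$. Then
\begin{equation}\label{mass}
Z_Y:=\sum_{(z,N)=1}\frac{\fS(z)}{z^s}=\fS(1)\prod_{p\nmid N}\frac{1+(h(p)-1)p^{-s}}{1-p^{-s}}\sim\frac{\varphi(N)}N\,\sigma\log Y .
\end{equation}
Let $z$ be a random positive integer coprime to $N$, taking each value with probability $\fS(z)z^{-s}/Z_Y$. Its valuations at different primes are independent, and
\begin{equation}\label{divides}
\PP(p\mid z)\le1/(p-2)\le p^{-2/3}\qquad(p\nmid N).
\end{equation}
Write $\tau(z)=\log z/\log Y$ and define the bounded function
\[U(z)=\frac{e^{\tau(z)}\,\one_{a\le\tau(z)\le b}}{1-\lambda(z)/2}.\]
The sum in Proposition \ref{average} is $Z_Y\,\EE[U(z)\beta(z)\one_{z\equiv x_0}]$, where congruences are modulo $N$.

Put $T=\log\log Y$ and let $\cP$ be the set of primes in $(\log Y,Y^{1/T}]$, so that $\sum_{p\in\cP}1/p\sim T$. Factor $z=z_0m$, where $m$ is composed of primes in $\cP$ and $z_0$ of primes outside it. The random variables $z_0$ and $m$ are independent.

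\begin{lemma}\label{weight}
We have $\EE[U(z)]\to2^\rho(b-a)$ and $\EE|U(z)-U(z_0)|\to0$.
\end{lemma}

\begin{proof}
The part of the Euler product \eqref{mass} over primes with $w_p=2$ is asymptotic to a positive multiple of $(s-1)^{-\rho}$ as $s\to1$. Hence $\EE[(z^\flat)^{-u/\log Y}]\to(1+u)^{-\rho}$ for $u\ge0$. The same holds for $z/z^\flat$ with $1-\rho$ in place of $\rho$. So $\tau(z^\flat)$ and $\tau(z/z^\flat)$ converge in law to independent gamma variables with shapes $\rho$ and $1-\rho$.

It follows that $(\tau(z),\lambda(z))$ converges in law to an independent pair $(\tau,\lambda)$, where $\tau$ has density $e^{-\tau}$ and $\lambda$ has the beta distribution with parameters $(\rho,1-\rho)$. The first claim follows from
\[\EE\Big[\frac1{1-\lambda/2}\Big]=\sum_{j\ge0}\frac{\rho(\rho+1)\cdots(\rho+j-1)}{j!\,2^j}=2^\rho .\]
For the second, note that $\EE[\tau(m)]\ll1/T$, and that $U$ is a bounded function of $(\tau,\lambda)$ which is continuous almost everywhere.
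\end{proof}

\subsection{Typical integers}
Call an integer $n\geq1$ coprime to $N$ \emph{regular} if $n\le Y^T$, $\omega(n)\le\log Y$, and $B(\fa)\le T^{1/2}$ for all $\fa\ne0$ with $n(\fa)\mid n$. Divisors of regular integers are regular. Let $\mathcal G$ be the event that:
\begin{itemize}
\item[(i)] $z$ is regular;
\item[(ii)] $\omega(z_0)\le T^{1/2}$;
\item[(iii)] $m$ is squarefree and has at least $T^{2/3}$ prime factors with $w_p>0$.
\end{itemize}

\begin{lemma}\label{typical}
We have $\PP(\mathcal G)\to1$.
\end{lemma}

\begin{proof}
We have $\EE[\tau(z)]\ll1$, $\EE[\omega(z)]\ll T$ and $\EE[\omega(z_0)]\ll\log T$. Markov's inequality deals with (ii) and with the first two conditions for regularity. The probability that $m$ is not squarefree is $O(1/\log Y)$. The count in (iii) is a sum of independent indicators with mean $\asymp T$, so Chebyshev's inequality applies to it.

There remains the condition on $B(\fa)$. By Lemma \ref{characters}, once $Y$ is large it holds for all $\fa\notin\mathcal E$ with $n(\fa)\le Y^T$. By \eqref{divides}, the probability that it fails for some $\fa\in\mathcal E$ is at most
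\[\sum_{\fa\in\mathcal E,\ B(\fa)>T^{1/2}}n(\fa)^{-2/3}.\]
This tends to $0$, because the full series converges and every $B(\fa)$ is finite.
\end{proof}

\subsection{Adding the primes of $m$ one at a time}

\begin{lemma}\label{three}
Uniformly in $z_0$ we have
\[\PP(z\equiv x_0\mid z_0)=\frac{1+o(1)}{\varphi(N)}\qquad\text{and}\qquad\EE\big[M(z)\one_{\mathcal G}\one_{z\equiv x_0}\mid z_0\big]\le\frac{3+o(1)}{\varphi(N)} .\]
\end{lemma}

\begin{proof}
For $p\in\cP$ put $\gamma_p=h(p)p^{-s}$. This is $(1+o(1))/p$, uniformly in $p$. A squarefree value $p_1\cdots p_k$ of $m$ has probability $\PP(m=1)\gamma_{p_1}\cdots\gamma_{p_k}$. Also
\begin{equation}\label{poisson}
\PP(m=1)\sim\exp\Big(-\sum_{p\in\cP}\gamma_p\Big),\qquad\sum_{p\in\cP}\gamma_p\sim T,\qquad\sum_{p\in\cP}\psi(p)\gamma_p=o(T)
\end{equation}
for each non-principal character $\psi$ modulo $N$. In particular $\EE[\psi(m)]\to0$ for these $\psi$, which gives the first claim.

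Call the pair $(p\bmod N,w_p)$ the \emph{type} of a prime $p\nmid N$. For each type $\mathbf t=(c,w)$ which occurs, let $\Gamma_{\mathbf t}$ be the sum of $\gamma_p$ over the primes of that type in $\cP$. By the Chebotarev density theorem, $\Gamma_{\mathbf t}\asymp T$.

Suppose $w>0$. The class $c$ determines the parity of $w_p$. So a prime $p\equiv c$ either has type $\mathbf t$, or has $w_p=0$ and hence $t_\fa(p)=0$ for all $\fa$. If $n$ is regular and $0\ne\fa\in\cS(n,x)$, then $n(\fa)\mid n$ and we obtain
\[\Big|\sum_{\substack{p\in\cP\text{ of type }\mathbf t\\ p\nmid n}}\gamma_pt_\fa(p)\Big|\le2B(\fa)+\frac{3\omega(n)}{\log Y}+o(T)=o(T),\]
uniformly in $n$ and $\fa$. Fix $0<\delta<1/10$. By \eqref{recursion}, for large $Y$ and all regular $n$,
\begin{equation}\label{contraction}
\sum_{\substack{p\in\cP\text{ of type }\mathbf t\\ p\nmid n}}\gamma_pM(np)\le\Gamma_{\mathbf t}\,A_w(M(n)),\qquad A_w(u)=(2^{-w}+\delta)u+3(1-2^{-w}).
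\end{equation}
This also holds for $w=0$ if we put $A_0(u)=u$. For $w>0$ and $u\ge0$ we have
\[A_w(3+8\delta+u)\le3+8\delta+\tfrac23u .\]

We may assume $\omega(z_0)\le T^{1/2}$. Fix types $\mathbf t_1,\dots,\mathbf t_k$, at least $T^{2/3}$ of which have $w>0$. Let $\sum^*$ run over the tuples of distinct primes $p_i\in\cP$ of these types for which $z_0p_1\cdots p_k$ is regular. Apply \eqref{contraction} to $p_k$, then to $p_{k-1}$, and so on. As each $A_w$ is affine with non-negative coefficients, we find for large $Y$ that
\[\frac{\sum^*\gamma_{p_1}\cdots\gamma_{p_k}M(z_0p_1\cdots p_k)}{\Gamma_{\mathbf t_1}\cdots\Gamma_{\mathbf t_k}}\le3+8\delta+(\tfrac23)^{T^{2/3}}M(z_0)\le3+9\delta,\]
where we have used $M(z_0)\ll4^{\omega(z_0)}$.

The types determine $p_1\cdots p_k$ modulo $N$. Summing over $k$ and over the types, we see that the conditional expectation in the statement is at most
\[(3+9\delta)\,\PP(m=1)\sum_{k\ge0}\frac1{k!}\sum_{\substack{p_1,\dots,p_k\in\cP\\ z_0p_1\cdots p_k\equiv x_0}}\gamma_{p_1}\cdots\gamma_{p_k},\]
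where the $p_i$ need no longer be distinct. The double sum equals
\[\frac1{\varphi(N)}\sum_{\psi\bmod N}\psi(z_0)\overline\psi(x_0)\exp\Big(\sum_{p\in\cP}\psi(p)\gamma_p\Big).\]
Since $\delta$ is arbitrary, the second claim follows from \eqref{poisson}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{average}]
The functions $U$ and $\beta$ are bounded. So Lemmas \ref{odd}, \ref{weight}, \ref{typical} and \ref{three} give
\begin{align*}
6\,\EE[U(z)\beta(z)\one_{z\equiv x_0}]&\le\EE\big[U(z_0)(M(z)-2)\one_{\mathcal G}\one_{z\equiv x_0}\big]+o(1)\\
&\le\frac{3-2}{\varphi(N)}\,\EE[U(z_0)]+o(1)=\frac{2^\rho(b-a)}{\varphi(N)}+o(1).
\end{align*}
Now multiply by $Z_Y$ and use \eqref{mass}.
\end{proof}

\section{Prime values of the cubic form}

We now count the prime values of $F$, first over all pairs $(x,z)$ in a box and then over those for which $\cS(z,x)$ is too large.

\subsection{The theorem of Heath-Brown--Moroz}
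The following extends Heath-Brown's theorem \cite{HB} on $x^3+2y^3$.

\begin{theorem}[\cite{HBM}]\label{HBM}
Let $F$ be an irreducible integral binary cubic form with $F(1,1)>0$. Let $a_1,a_2$ and $N\ge1$ be integers such that $G(u,v)=F(a_1+Nu,a_2+Nv)$ has no fixed prime divisor, and let $r_G(p)$ be the number of zeros of $G$ in $\mathbb F_p^2$. There is a constant $c_0>0$ such that, with $\eta=(\log X)^{-c_0}$, the number of pairs of integers $X<u,v\le(1+\eta)X$ with $G(u,v)$ prime is asymptotic to
\[\frac{\eta^2X^2}{3\log X}\prod_p\frac{1-r_G(p)/p^2}{1-1/p}.\]
\end{theorem}

We apply this to our form with $a_1=a_2=x_0$. Then $r_G(p)=0$ for $p\mid N$ and $r_G(p)=1+(p-1)\nu(p)$ otherwise, so the product is $\sigma$. Put
\[I(X)=\{x_0+Nu:u\in\Z,\ X<u\le(1+\eta)X\}\]
and let $\mathcal A(X)$ be the set of $(x,z)\in I(X)^2$ with $F(x,z)$ prime. Thus
\begin{equation}\label{all}
|\mathcal A(X)|\sim\frac{\sigma\eta^2X^2}{3\log X}.
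\end{equation}

Let $\mathcal B(X)\subseteq\mathcal A(X)$ consist of the pairs with $\dim\cS(z,x)\ge3$. The aim of this section is the following bound.

\begin{proposition}\label{sieve}
As $X\to\infty$ we have
\[|\mathcal B(X)|\le\Big(\frac32+o(1)\Big)\frac{\eta X}{\log X}\sum_{z\in I(X)}\frac{\fS(z)\beta(z)}{1-\lambda(z)/2}+o\Big(\frac{\eta^2X^2}{\log X}\Big).\]
\end{proposition}

Sieving each $z$ separately would give a level of distribution of at most $X$. That loses a factor of at least $6$, which is too much. We gain what we need by averaging over $z$.

\subsection{A large sieve for the roots of $g$}
Let $\mathcal R(Q)$ be the set of pairs $(q,r)$ with $q\le Q$ squarefree, $r\in\Z/q\Z$ and $g(r)\equiv0\pmod q$.

\begin{lemma}\label{large}
For $Q,H\ge1$ and complex numbers $a_h$ we have
\[\sum_{(q,r)\in\mathcal R(Q)}\Big|\sum_{|h|\le H}a_he(hr/q)\Big|^2\ll Q^{1/2+\varepsilon}(Q+H)\sum_{|h|\le H}|a_h|^2 .\]
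\end{lemma}

\begin{proof}
Write $\|\cdot\|$ for the distance to the nearest integer. Given $\alpha\in\mathbb R$, choose $1\le b\le Q^{1/2}$ with $\|b\alpha\|\le Q^{-1/2}$. If $(q,r)\in\mathcal R(Q)$ and $\|r/q-\alpha\|\le1/Q$, then $br\equiv j\pmod q$ for some $|j|\le2Q^{1/2}$. So $q$ divides the non-zero integer $b^3g(j/b)$. There are thus $O(Q^{1/2+\varepsilon})$ possibilities for $q$, and for each of them at most three for $r$. Hence $\mathcal R(Q)$ can be divided into $O(Q^{1/2+\varepsilon})$ sets in which the fractions $r/q$ are $1/Q$-spaced modulo $1$. Apply the large sieve inequality to each set.
\end{proof}

\subsection{The level of distribution}
Fix a small $\delta>0$. Choose a smooth function $0\le\Phi\le1$ which equals $1$ on $I(X)$, is supported on an interval of length $(1+\delta)N\eta X$, and satisfies $\Phi^{(j)}\ll_j(\eta X)^{-j}$.

\begin{lemma}\label{level}
Let $\psi$ be a primitive Dirichlet character of conductor $k$. Let $c_n$ be complex numbers with $|c_n|\le1$, supported on multiples $n$ of $k$ with $n\asymp X$. For $1\le Q\le X^2$ we have
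\[\sum_{(q,r)\in\mathcal R(Q)}\Bigg|\sum_{(n,q)=1}c_n\Bigg(\sum_{\substack{x\equiv rn\ (q)\\(x,n)=1}}\psi(x)\Phi(x)-\one_{k=1}\frac{\varphi(n)}{nq}\int\Phi\Bigg)\Bigg|\ll\frac{X^{1+\varepsilon}Q^{3/4}}{k^{1/2}}.\]
\end{lemma}

\begin{proof}
It suffices to treat the moduli $R/2<q\le R$ coprime to $k$, for $1\le R\le Q$. Let $\psi_n$ be the character modulo $n$ induced by $\psi$, and put $G_n(h)=\sum_{y\bmod n}\psi_n(y)e(hy/n)$. Removing the condition $(y,n/k)=1$ by M\"obius inversion gives
\begin{equation}\label{gauss}
|G_n(h)|\le k^{1/2}\sum_{j\mid(h,n/k)}j .
\end{equation}
Write $x=rn+qy$, so that $\psi_n(x)=\psi(q)\psi_n(y)$. By Poisson summation the sum over $x$ is
\[\frac{\psi(q)}{qn}\sum_{h\in\Z}G_n(h)\,\widehat\Phi\Big(\frac h{qn}\Big)e\Big(\frac{hr}q\Big).\]
The term $h=0$ is the one subtracted in the statement. The terms with $|h|>H=RX^\varepsilon$ are negligible.

To separate $q$ from $n$ we write $q^{-1}\widehat\Phi(h/qn)=\int\Phi(qu)e(-hu/n)\,du$, where $|u|\ll X/R$, and $\one_{(n,q)=1}=\sum_{l\mid(n,q)}\mu(l)$. The expression to be bounded is then
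\[\ll\frac XR\sup_u\sum_{\substack{l\le R\\(l,k)=1}}\ \sum_{\substack{(q,r)\in\mathcal R(R)\\ l\mid q}}\Big|\sum_{0<|h|\le H}a_he(hr/q)\Big|,\qquad a_h=\sum_{kl\mid n}\frac{c_n}nG_n(h)e(-hu/n).\]
By \eqref{gauss},
\[|a_h|\ll\frac{k^{1/2}}X\sum_{j\mid h}j\cdot\frac X{k\,\mathrm{lcm}(j,l)}\ll X^\varepsilon\frac{(h,l)}{k^{1/2}\,l}.\]
Since $\sum_{0<|h|\le H}(h,l)^2\ll Hl^{1+\varepsilon}$, we obtain $\sum|a_h|^2\ll X^{O(\varepsilon)}R/(kl)$. There are $O(X^\varepsilon R/l)$ pairs $(q,r)$ with $l\mid q$. The Cauchy--Schwarz inequality and Lemma \ref{large} now give the bound
\[X^{O(\varepsilon)}\frac XR\sum_{l\le R}\Big(\frac Rl\Big)^{1/2}\Big(R^{3/2}\cdot\frac R{kl}\Big)^{1/2}\ll\frac{X^{1+O(\varepsilon)}R^{3/4}}{k^{1/2}}.\qedhere\]
\end{proof}

\subsection{The upper bound sieve}
We use the upper bound weights $\xi_q$ of the linear sieve, with level $Q$ and sifting range $p<Q^{1/2}$ (see \cite[Chapters 11--12]{FrI}). They are supported on squarefree $q\le Q$ and satisfy $|\xi_q|\le1$. The sum $\sum_{q\mid n}\xi_q$ is non-negative, and equals $1$ if $n$ has no prime factor below $Q^{1/2}$. Moreover, suppose that $\varrho$ is multiplicative with $0\le\varrho(p)<1$, and that
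\[\prod_{y_1\le p<y_2}(1-\varrho(p))^{-1}\le\frac{\log y_2}{\log y_1}\Big(1+\frac{C_1}{\log y_1}\Big)\qquad(2\le y_1<y_2).\]
Then, with $\gamma$ denoting Euler's constant,
\begin{equation}\label{linear}
\sum_q\xi_q\varrho(q)\le(e^\gamma+o(1))\prod_{p<Q^{1/2}}(1-\varrho(p))
\end{equation}
as $Q\to\infty$, where the error depends only on $C_1$.

\begin{proof}[Proof of Proposition \ref{sieve}]
Divide $I(X)$ into $O(1/\delta)$ sets $\mathcal Z$, on each of which $\lambda_0-\delta\le\lambda(z)\le\lambda_0$ for some $\lambda_0\in[0,1]$. For one such set put
\[Q=X^{\frac43(1-\lambda_0/2)-\delta}.\]
Let $b_z$ be the indicator function of those $x$ with $x\equiv x_0\pmod N$, $(x,z)=1$ and $\dim\cS(z,x)\ge3$. The values of $F$ on $I(X)^2$ are $\asymp X^3$. So the number of pairs in $\mathcal B(X)$ with $z\in\mathcal Z$ is at most
\begin{equation}\label{sifted}
\sum_{z\in\mathcal Z}\sum_xb_z(x)\Phi(x)\sum_{q\mid F(x,z)}\xi_q .
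\end{equation}

The function $b_z$ depends only on $x$ modulo $N$ and on the symbols $(\frac xp)$ with $p\mid z^\flat$, once $(x,z)=1$. So we can write
\[b_z(x)=\one_{(x,Nz)=1}\sum_\psi c(z,\psi)\psi(x),\qquad|c(z,\psi)|\le1,\qquad c(z,1)=\frac{\beta(z)}{\varphi(N)}.\]
Here $\psi$ is the product of a primitive character of conductor dividing $N$ and a Jacobi symbol $(\frac\cdot k)$, with $k$ a squarefree divisor of $z^\flat$. Thus $k\ll X^{\lambda_0}$, and there are $O(1)$ characters for each $k$.

Let $(x,Nz)=1$. By \eqref{F}, we have $q\mid F(x,z)$ if and only if $(q,Nz)=1$ and $x\equiv rNz\pmod q$ for a root $r$ of $g$ modulo $q$. There are $\nu(q)=\prod_{p\mid q}\nu(p)$ such roots. We apply Lemma \ref{level} to each $\psi$, with $n=Nz$. The total error is
\[\ll X^{1+\varepsilon}Q^{3/4}X^{\lambda_0/2}=X^{2-3\delta/4+\varepsilon}.\]
Hence \eqref{sifted} equals
\[\frac1N\Big(\int\Phi\Big)\sum_{z\in\mathcal Z}\beta(z)\frac{\varphi(z)}z\sum_{(q,Nz)=1}\xi_q\frac{\nu(q)}q+O(X^{2-\delta/2}).\]

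Now use \eqref{linear} with $\varrho(p)=\one_{p\nmid Nz}\,\nu(p)/p$. By the prime ideal theorem we may take $C_1$ independent of $z$. Since $z$ has $O(1)$ prime factors of size at least $Q^{1/2}$, Mertens' theorem gives
\[\frac{\varphi(z)}z\sum_{(q,Nz)=1}\xi_q\frac{\nu(q)}q\le(2+o(1))\frac{\fS(z)}{\log Q}\le\Big(\frac32+C_2\delta+o(1)\Big)\frac{\fS(z)}{(1-\lambda(z)/2)\log X},\]
uniformly in $z\in\mathcal Z$, with $C_2$ absolute. Finally $\int\Phi\le(1+\delta)N\eta X$. Sum over the sets $\mathcal Z$ and let $\delta\to0$.
\end{proof}

\section{Main theorems for $2^\infty$-Selmer ranks}

We now compare the two counts of the previous section.

\begin{theorem}\label{proportion}
Let $0<a<1$. For every sufficiently large $Y$ there is an $X\in[Y^a,Y]$ such that at least $1/20$ of the pairs $(x,z)\in\mathcal A(X)$ have $\dim\cS(z,x)=1$.
\end{theorem}

\begin{proof}
Suppose this fails for arbitrarily large $Y$. By Lemma \ref{odd}, we then have $|\mathcal B(X)|>\frac{19}{20}|\mathcal A(X)|$ for all $X\in[Y^a,Y]$. By \eqref{all} and Proposition \ref{sieve},
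\[\frac1{\eta X}\sum_{z\in I(X)}\frac{\fS(z)\beta(z)}{1-\lambda(z)/2}\ge\frac{19}{20}\cdot\frac29\,\sigma+o(1)=\frac{19}{90}\,\sigma+o(1)\]
throughout this range. Integrate against $dX/X$. For $z=x_0+Nu$, the set of $X$ with $z\in I(X)$ is an interval ending at $u$ of length $(1+o(1))u(\log u)^{-c_0}$. So $z$ receives weight at most $(1+o(1))N/z$. All the $z$ which occur lie in $[Y^a,Y^b]$, for any fixed $b>1$. Proposition \ref{average} therefore gives
\[\frac{19}{90}(1-a)\le\frac{2^\rho}6(b-a).\]
Letting $b\to1$ we get $19/15\le2^{1/3}$. This is false, since $19^3=6859>6750=2\cdot15^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Enlarge $\Sigma$ so that it is as in \S2, and choose the model as in \S\ref{model}. We may assume $\varepsilon<1$. Take $Y\asymp D^{1/4}$ such that $zF(x,z)\le D$ for all $(x,z)\in\mathcal A(X)$ and all large $X\le Y$. Apply Theorem \ref{proportion} with $a=1-\varepsilon$. By \eqref{all} we obtain
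\[\gg X^2(\log X)^{-2c_0-1}\gg D^{1/2-2\varepsilon/3}\]
pairs in $\mathcal A(X)$ with $\dim\cS(z,x)=1$. Since $x/z\to1$, Proposition \ref{criterion} applies to them all. So the squarefree part of $zF(x,z)$ has the required properties.

It remains to see that few pairs give the same twist. The prime $\ell=F(x,z)\asymp X^3$ is the largest prime factor of the squarefree part, and $x/z$ is one of at most three roots of $f$ modulo $\ell$. If $(x,z)$ and $(x',z')$ give the same $\ell$ and the same root, then $\ell$ divides $xz'-x'z=O(X^2)$. So $xz'=x'z$, and the two coprime pairs are equal. Each twist thus arises at most three times.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Because $\Q$ has a real place, both parities of $\rk_2$ occur among the quadratic twists of $E$; see \cite{KMR13}, or \cite[Theorem 1.2]{Mor} and the remark following it. Choose $d_0$ with $\rk_2(E^{d_0})$ even. Now apply Theorem \ref{local} to $E^{d_0}$, with $D/|d_0|$ and $\varepsilon/2$ in place of $D$ and $\varepsilon$.
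\end{proof}

\end{document}
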